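\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{{\bar p}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dimension reduction for doubling subsets of $L_p$]{Polylogarithmic dimension reduction for doubling subsets of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<\infty$ and $\e>0$, every $n$-point doubling subset of $L_p$ embeds with distortion $1+\e$ into $\ell_p^k$ with $k=(\log n)^{O(1)}$. We also determine, up to a factor of $(\log n)^{o(1)}$, the worst-case distortion of such sets in $\ell_p^k$ when $k$ is at least a fixed positive power of $\log n$. The lower bound of Lafforgue and Naor turns out to be sharp in this sense for $p>2$, and to have no analogue for $1<p\le 2$.
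\end{abstract}

\maketitle

\section{Introduction}

A metric space is called $K$-doubling if each of its balls is contained in a union of $K$ balls whose radius is half as large. Subsets of a $k$-dimensional normed space are $2^{O(k)}$-doubling. We study the converse for finite subsets of $L_p$: how many coordinates does a doubling set need?

Lang and Plaut~\cite{LP01} asked if a bounded number suffices when $p=2$. The corresponding statement for $p>2$ was refuted by Lafforgue and Naor~\cite{LN14} and by Bartal, Gottlieb and Neiman~\cite{BGN15}; see also~\cite{BSS21}. Quantitatively, \cite[Remark~1.4]{LN14} provides $n$-point $O(1)$-doubling subsets of $L_p$, $p>2$, whose distortion in $\ell_p^k$ is at least a constant multiple of
\begin{equation}\label{eq:LN}
\left(\frac{\log n}{k}\right)^{\frac12-\frac1p},
\end{equation}
and asks whether there is a similar bound for $1<p\le 2$. The Lang--Plaut question itself was recently answered negatively~\cite{Ope26a}, so for every $p$ the dimension has to grow with $n$.

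For $p=1$ this growth is polynomial. There are $O(1)$-doubling subsets of $L_1$ that need dimension $n^{\Omega(1/D^2)}$ for distortion $D$~\cite{BC05,LMN05}. For $p=2$ logarithmic dimension suffices by the Johnson--Lindenstrauss lemma~\cite{JL84}, and for $p=\infty$ it suffices by~\cite{Nei16}. For the remaining values of $p$, the best upper bound at constant distortion that we know of makes no use of the doubling condition. It is the bound $\exp(O((\log n)^{\gamma}))$ of~\cite{Ope26b}, where $\gamma=2-p$ if $p<2$ and $\gamma=1-2/p$ if $p>2$. Our main result improves this exponentially for doubling sets.

\begin{theorem}\label{thm:main1}
For every $p\in(1,\infty)$ there is $C_p<\infty$ with the following property. If $n\ge 3$, $K\ge 2$ and $\e\in(0,1/2]$, then every $n$-point $K$-doubling subset of $L_p$ embeds with distortion $1+\e$ into $\ell_p^k$ for some
$$
k\le \left(\frac{\log n}{\e}\right)^{C_p(\log K)^{p+1}/\e^p}.
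$$
\end{theorem}

By~\eqref{eq:LN}, a power of $\log n$ cannot be avoided when $p>2$, and we have seen that the theorem fails when $p=1$. The earlier dimension reduction theorems for doubling sets in~\cite{GK09,BRS11,BG14} concern snowflakes of the metric, or a limited range of distances, and $p\le 2$ or $p=\infty$. Theorem~\ref{thm:main1} preserves the metric itself at all scales.

Our second result identifies the correct powers of $\log n$, at the price of a lower order factor in the distortion. Throughout, $\pp=\max\{p,2\}$.

\begin{theorem}\label{thm:main2}
Fix $p\in(1,\infty)$, $K\ge 2$ and $\alpha>0$, and let $n$ be large enough in terms of these parameters. For every integer $k\ge(\log n)^\alpha$, every $n$-point $K$-doubling subset of $L_p$ embeds into $\ell_p^k$ with distortion at most
$$
(\log n)^\alpha\max\left\{1,\frac{\log n}{k}\right\}^{\frac12-\frac1\pp}.
$$
It also embeds into Hilbert space with distortion at most $(\log n)^{\frac12-\frac1\pp+\alpha}$.
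\end{theorem}

Thus, for $p>2$ and these values of $k$, the bound~\eqref{eq:LN} is sharp up to a factor of $(\log n)^{o(1)}$. For $1<p\le2$ the dimension and the distortion can both be $(\log n)^{o(1)}$, so the question of~\cite[Remark~1.4]{LN14} has a negative answer. The doubling hypothesis is essential for the Hilbertian assertion when $p<2$, since the $n$-point Hamming cube in $\ell_p$ has Euclidean distortion $(\log_2 n)^{1/p-1/2}$.

We write $A\lesssim B$ when $A\le CB$ for a universal constant $C$. Subscripts on $\lesssim$, on $O(\cdot)$ or on a constant list the parameters on which it may depend. Balls are closed. An $r$-net is a maximal subset whose points are at mutual distance at least $r$. When a pair of points $x,y$ is under discussion, we abbreviate $F(x)-F(y)$ to $\nabla F$ and $d(x,y)$ to $d$, and likewise for other metrics.

Both theorems will be deduced from statements about sets with few scales. If $\kappa=\log_2K$, then every subset of a $K$-doubling space has the following property for $0<r\le R$:
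\begin{equation}\label{eq:packing}
\begin{gathered}
\text{a ball of radius $R$ contains at most $(4R/r)^\kappa$ points}\\
\text{at mutual distance at least $r$.}
\end{gathered}
\end{equation}
For $\kappa\ge1$ and $L\ge2$, a \emph{$(\kappa,L)$-space} is a finite metric space that satisfies~\eqref{eq:packing} and has all its nonzero distances in $[1,2^L]$.

\begin{theorem}\label{thm:main3}
Let $p\in(1,\infty)$ and $\e\in(0,1/2]$. Every $(\kappa,L)$-space $X\subseteq\ell_p^N$ embeds with distortion $1+\e$ into $\ell_p^k$ for some $k\le L^{C_p\kappa^{p+1}/\e^p}$.
\end{theorem}

\begin{theorem}\label{thm:main4}
For $p\in(1,\infty)$, $\kappa\ge1$ and $\alpha\in(0,1)$ there is $C=C(p,\kappa,\alpha)$ with the following property. If $X$ is a $(\kappa,L)$-space and $F:X\to\ell_p^N$ is $1$-Lipschitz, then there are $k\le CL^{1+\alpha}$ and $U:X\to\ell_\pp^k$ such that all pairs of points satisfy
$$
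\|\nabla F\|_p-\frac dL\le\|\nabla U\|_\pp\le CL^\alpha\left(\|\nabla F\|_p+\frac dL\right).
$$
If $p=2$, then one can take $k\le CL^\alpha$.
\end{theorem}

The passage to arbitrary finite sets uses the next lemma, which is proved in Section~\ref{sec:average}. The aspect ratio of a finite metric space is its diameter divided by its smallest nonzero distance.

\begin{lemma}\label{lem:glue}
There is a universal constant $C$ with the following property. Let $X$ be an $n$-point metric space, $Z$ a normed space, $p,D\in[1,\infty)$ and $\e\in(0,1/2]$. If every subset of $X$ of aspect ratio at most $n^{CD/\e}$ embeds into $Z$ with distortion $D$, then $X$ embeds into $Z\oplus_pZ$ with distortion $(1+\e)D$.
\end{lemma}

A finite subset of $L_p$ is isometric to a subset of some $\ell_p^N$~\cite{Bal90}. So Theorem~\ref{thm:main1} follows from Theorem~\ref{thm:main3} with $L=O(\e^{-1}\log n)$ and Lemma~\ref{lem:glue}, both applied with $\e/3$ in place of $\e$.

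To deduce Theorem~\ref{thm:main2}, let $X$ be the given set, write $\lambda=\log n$, and let $\beta>0$ be a small multiple of $\min\{\alpha,1\}$. Apply Theorem~\ref{thm:main4} to inclusion maps, with exponent $\beta$ and $L=\lambda^{1+3\beta}$. It shows that the subsets of $X$ of aspect ratio at most $2^L$ embed into $\ell_\pp$ with distortion $\lambda^{2\beta}$, using $\lambda^{1+O(\beta)}$ coordinates. By Lemma~\ref{lem:glue}, $X$ embeds into $\ell_\pp^{k_0}$ with distortion $2\lambda^{2\beta}$, where $k_0\le\lambda^{1+O(\beta)}$.

Given an integer $1\le b\le k_0$, split the coordinates into $b$ blocks of size at most $2k_0/b$ and use the Euclidean norm on each block. After rescaling we obtain maps $F_1,\dots,F_b$ from $X$ to Euclidean spaces such that
$$
\frac d{D_1}\le\Big(\sum_{i=1}^b\|\nabla F_i\|_2^\pp\Big)^{1/\pp}\le d,
\qquad D_1=\lambda^{O(\beta)}\Big(\frac{k_0}b\Big)^{\frac12-\frac1\pp}.
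$$
The case $b=1$ is the last assertion of Theorem~\ref{thm:main2}.

Now take $L=\lambda^{10}$. On any subset of $X$ of aspect ratio at most $2^L$, apply the case $p=2$ of Theorem~\ref{thm:main4} to each $F_i$. The resulting maps take values in $\ell_2^{k_1}$ with $k_1=\lambda^{O(\beta)}$, a space that is $\sqrt{k_1}$-isomorphic to $\ell_p^{k_1}$. The additive errors total at most $bd/L\le d/(2D_1)$. Choose $b=1$ if $p\le2$, and $b=\min\{k_0,\lfloor k/(2k_1)\rfloor\}$ if $p>2$. Then each such subset embeds into $\ell_p^{bk_1}$ with distortion $\lambda^{O(\beta)}D_1\le\lambda^2$. Since $2bk_1\le k$, a second application of Lemma~\ref{lem:glue} gives Theorem~\ref{thm:main2}.

\begin{remark}
We do not determine the best exponent of $\log n$ in Theorem~\ref{thm:main1}. In particular, we do not know whether bounded distortion is possible in dimension $(\log n)^{1+o(1)}$ for $p>2$, or in dimension $(\log n)^{o(1)}$ for $1<p<2$.
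\end{remark}

\subsection{Averaging over radii}\label{sec:average}
All of our constructions average over balls of varying radius. The cost is the logarithm of a volume ratio, and it telescopes over scales. This principle is familiar from random partitions and Lipschitz extension~\cite{CKR04,LN05}, and we need only a simple form of it.

\begin{lemma}\label{lem:average}
Let $(X,\rho)$ be a finite metric space and $Y\subseteq X$. Let $\nu_{x,s}$ be the uniform probability measure on $Y\cap B_\rho(x,s)$. If $0<s_0\le s_1$ and $\rho(x,y),\rho(x,Y)\le s_0/2$, then
$$
\int_{s_0}^{s_1}\|\nu_{x,s}-\nu_{y,s}\|_1\,ds\le4\rho(x,y)\log|Y\cap B_\rho(x,2s_1)|.
$$
\end{lemma}

\begin{proof}
Put $v(s)=\log|Y\cap B_\rho(x,s)|$, which is nonnegative and nondecreasing for $s\ge s_0/2$. The supports of $\nu_{x,s}$ and $\nu_{y,s}$ contain $Y\cap B_\rho(x,s-\rho)$ and lie in $Y\cap B_\rho(x,s+\rho)$. Hence
$$
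\|\nu_{x,s}-\nu_{y,s}\|_1\le2\big(1-e^{v(s-\rho)-v(s+\rho)}\big)\le2\big(v(s+\rho)-v(s-\rho)\big).
$$
The integral of the right side over $[s_0,s_1]$ is at most $4\rho\, v(s_1+\rho)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Let $\gamma=c\e/D$ for a small universal $c>0$, and let $T=\gamma^{-1}\log n$. For $b\in\mathbb Z$ put $r_b=e^{(b-1)T}$ and $R_b=2e^{(b+1)T}$. Join two points of $X$ when their distance is at most $R_b$, and choose a $\gamma r_b$-net in each component of this graph. These nets have aspect ratio at most $2ne^{2T}/\gamma\le n^{O(1/\gamma)}$. Map each point to a closest net point in its component, and embed each net into $Z$ using the hypothesis. This gives $H_b:X\to Z$ with
\begin{equation}\label{eq:Hb}
d/D-2\gamma r_b\le\|\nabla H_b\|\le d+2\gamma r_b\qquad\text{whenever } d\le R_b.
\end{equation}

Let $a(t)=(1-|t|)/((1-|t|)^p+|t|^p)^{1/p}$ on $[-1,1]$ and $a(t)=0$ elsewhere, and put $a_b(t)=a(t/T-b)$. Then $\sum_ba_b^p=1$ and $\sum_b|a_b'|\lesssim1/T$. With $\nu_{x,s}$ as in Lemma~\ref{lem:average} for $Y=X$ and $\rho=d$, define
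$$
\Psi_b(x)=\int_\R a_b'(t)\Big(\int H_b\,d\nu_{x,e^t}\Big)dt.
$$
Since $\int a_b'=0$, only finitely many of the maps $\Psi_b$ are nonzero.

Fix $x\ne y$, put $t_0=\log(2d)$, and let $s=e^t$ with $t$ in the support of $a_b$. By~\eqref{eq:Hb}, the vector $\int H_b\,d(\nu_{x,s}-\nu_{y,s})$ is within $O(s)$ of $\nabla H_b$. If $t\ge t_0$, its norm is also $O(s\|\nu_{x,s}-\nu_{y,s}\|_1)$. Using the first estimate for $t<t_0$ and the second for $t\ge t_0$, we get
$$
\sum_b\|\nabla\Psi_b-a_b(t_0)\nabla H_b\|\lesssim\frac1T\Big(d+\int_{2d}^\infty\|\nu_{x,s}-\nu_{y,s}\|_1ds\Big)\lesssim\gamma d.
$$
At most one even and one odd $b$ have $a_b(t_0)\ne0$, and they satisfy $r_b\le2d\le R_b$. It follows from~\eqref{eq:Hb} that the map $\Psi=(\sum_{b\text{ even}}\Psi_b,\sum_{b\text{ odd}}\Psi_b)$ satisfies $(1/D-O(\gamma))d\le\|\nabla\Psi\|\le(1+O(\gamma))d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main3}}

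Let $X\subseteq\ell_p^N$ be a $(\kappa,L)$-space. Equip $\Omega=\{1,\dots,N\}\times(0,\infty)$ with the product $\mu$ of counting measure and $pt^{-p-1}dt$. For $\omega=(i,t)$ define $f_\omega:X\to\R$ by $f_\omega(x)=tx_i$. For all distinct $x,y\in X$ and $u>0$,
\begin{equation}\label{eq:tail}
\mu\{|\nabla f|>ud\}=\sum_{i=1}^N\Big(\frac{|x_i-y_i|}{ud}\Big)^p=u^{-p}.
\end{equation}
So the part of $\nabla f/d$ whose modulus lies between $1$ and $M$ has the same $L_p(\mu)$ norm for every pair, namely $(p\log M)^{1/p}$. We want to realize this part, approximately, by the increments of actual functions on $X$.

The measure $\mu$, the use of a difference of truncations, and the concluding Poisson sampling all appear in~\cite{Ope26b}. There the truncated increments are corrected by an electrical projection, with an error that is a power of $\log n$. The new ingredient here is the following lemma, whose error is only a power of $\log L$.

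\begin{lemma}\label{lem:truncate}
Let $\Lambda=L^{C\kappa}$, where $C$ is a large universal constant. There are functions $g_\omega:X\to\R$, measurable in $\omega$, with the following properties.
\begin{enumerate}
\item For every $x\in X$ we have $\mu\{\omega:g_\omega(x)\ne f_\omega(x)\}\le\Lambda$.
\item Every $g_\omega$ is $\Lambda$-Lipschitz.
\item For every pair of points,
$$
\big\|\nabla g-\nabla f\cdot\mathbf 1_{\{|\nabla f|\le d\}}\big\|_{L_p(\mu)}\lesssim_p\kappa(\log\Lambda)^{1/p}d.
$$
\end{enumerate}
\end{lemma}

As in the classical Lipschitz truncation of Sobolev functions~\cite{AF84}, we smooth $f_\omega$ near each point at the largest scale at which it is too steep. Smoothing with respect to $d$ would incur a fixed cost at each of about $L$ scales. We instead smooth with respect to a metric defined by only those $\omega$ that stop at the given scale and place. These sets of parameters have bounded overlap, and this makes the costs summable.

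\begin{proof}
\emph{The stopping scale.} For $j\ge0$ let $N_j$ be a $2^j/(4L^2)$-net of $X$. Choosing the nets from coarse to fine, we may assume that $X=N_0\supseteq N_1\supseteq\cdots$. Call a triple $(j,u,v)$ \emph{$\omega$-bad} if
$$
u,v\in N_j,\qquad d(u,v)\le200\cdot2^j,\qquad|f_\omega(u)-f_\omega(v)|>d(u,v).
$$
This forces $|N_j|\ge2$, and hence $j\lesssim L$. Let $\sigma_\omega(x)$ be the maximum of $0$ and of the numbers $2^{j+1}-d(x,u)/100$ over all $\omega$-bad triples $(j,u,v)$. The function $\sigma_\omega$ is $\frac1{100}$-Lipschitz, and
\begin{equation}\label{eq:good}
\sigma_\omega(x)<2^j\implies f_\omega\text{ is $1$-Lipschitz on }N_j\cap B(x,100\cdot2^j).
\end{equation}

Put $B_x=\{\omega:\sigma_\omega(x)>0\}$. If $\omega\in B_x$, then there is an $\omega$-bad triple with $u,v\in B(x,400\cdot2^j)$. By~\eqref{eq:packing} there are $O(L)(6400L^2)^{2\kappa}$ candidates for this triple. By~\eqref{eq:tail} each of them is bad on a set of measure at most $1$. Therefore $\mu(B_x)\le\Lambda$.

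Set $q=p-(p-1)/\log\Lambda\in[1,p)$, so that $\Lambda^{p-q}=e^{p-1}$. If $\mu(E)\le\Lambda$, then splitting the integral at $|\nabla f|=d/\Lambda$ and using~\eqref{eq:tail} gives
\begin{equation}\label{eq:beta}
\|\nabla f\|_{L_q(E)}\le\beta d,\qquad\text{where}\quad\beta^q=1+\frac{p\Lambda^{p-q}}{p-q}\lesssim_p\log\Lambda.
\end{equation}

\smallskip
\emph{Partitions of unity.} For $j\ge1$ let $Z_j$ be a $2^j$-net of $X$. Let $(\varphi_{j,z}(x))_{z\in Z_j}$ be the average over $s\in[2^{j+1},2^{j+2}]$ of the uniform probability measure on $Z_j\cap B(x,s)$. Then $\varphi_{j,z}$ vanishes outside $B(z,2^{j+2})$, and
\begin{equation}\label{eq:phi}
\sum_{z\in Z_j}|\nabla\varphi_{j,z}|\lesssim\kappa d/2^j.
\end{equation}
This is trivial if $d>2^j$, and otherwise it follows from Lemma~\ref{lem:average} and~\eqref{eq:packing}.

Let $(\theta_j)_{j\ge0}$ be the piecewise linear partition of unity on $[0,\infty)$ with nodes $\frac12,1,2,\dots$, where $\theta_0=1$ on $[0,\frac12]$ and $\theta_j(2^{j-1})=1$. For $j\ge1$ the function $\theta_j$ is $2^{2-j}$-Lipschitz and vanishes outside $(2^{j-2},2^j)$. For $j\ge1$ and $z\in Z_j$ put
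$$
a_{j,z}(x)=\theta_j(\sigma_\omega(x))\varphi_{j,z}(x),\qquad
E_{j,z}=\{\omega:2^{j-3}<\sigma_\omega(z)<2^{j+1}\}\subseteq B_z.
$$
We suppress $\omega$ from the notation where possible. Only $O(L)$ values of $j$ give a nonempty $E_{j,z}$, and all sums below run over these values.

If $\varphi_{j,z}(x)>0$, then $|\sigma(x)-\sigma(z)|\le2^j/25$. Thus $a_{j,z}(x)>0$ implies $\omega\in E_{j,z}$. Also, $\varphi_{j,z}(x)>0$ and $\omega\in E_{j,z}$ together imply $0.08<\sigma(x)/2^j<2.1$, which holds for at most five values of $j$. Hence
\begin{equation}\label{eq:overlap}
a_{j,z}(x)\le\varphi_{j,z}(x)\mathbf 1_{E_{j,z}}
\qquad\text{and}\qquad
\sum_{j,z}\varphi_{j,z}(x)\mathbf 1_{E_{j,z}}\le5\cdot\mathbf 1_{B_x}.
\end{equation}

\smallskip
\emph{Local smoothing.} Define metrics on $X$, which do not depend on $\omega$, by
$$
\rho_{j,z}(x,y)=\frac1\beta\|f(x)-f(y)\|_{L_q(E_{j,z})}+\frac{d(x,y)}L.
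$$
Fix $j,z$ and write $\rho=\rho_{j,z}$. By~\eqref{eq:beta} we have $d/L\le\rho\le2d$. Let $s_0=2^j/L^2$ and $s_1=2^j/L$, and let $\nu_{x,s}$ be the uniform probability measure on $N_j\cap B_\rho(x,s)$. For every $x$ we have $\rho(x,N_j)\le s_0/2$ and
\begin{equation}\label{eq:count}
\log|N_j\cap B_\rho(x,2s_1)|\le\log|N_j\cap B(x,2^{j+1})|\lesssim\kappa\log L.
\end{equation}
Define
$$
\nu_x^{j,z}=\frac1{\log L}\int_{s_0}^{s_1}\nu_{x,s}\frac{ds}s,
\qquad e_{j,z}(x)=\int f\,d\nu_x^{j,z}-f(x).
$$
The probability measure $\nu_x^{j,z}$ is supported on $N_j\cap B(x,2^j)$. We claim that
\begin{gather}
\|e_{j,z}(x)\|_{L_q(E_{j,z})}\le\beta2^j/L,\qquad
\|\nabla e_{j,z}\|_{L_q(E_{j,z})}\lesssim\kappa\beta\rho,\label{eq:e}\\
\|\nu_x^{j,z}-\nu_y^{j,z}\|_1\lesssim\kappa\rho/s_0\lesssim\kappa L^2d/2^j.\label{eq:tv}
\end{gather}

The map $f:(X,\rho)\to L_q(E_{j,z})$ is $\beta$-Lipschitz, which gives the first bound in~\eqref{eq:e}. It also shows that the norm of $\int f\,d(\nu_{x,s}-\nu_{y,s})$ is at most $5\beta\rho$ when $s<2\rho$, and at most $2\beta s\|\nu_{x,s}-\nu_{y,s}\|_1$ when $s\ge2\rho$. Integrate against $ds/(s\log L)$ and use Lemma~\ref{lem:average} and~\eqref{eq:count}. The two factors $\log L$ cancel, and we obtain the second bound in~\eqref{eq:e}. The bound~\eqref{eq:tv} is trivial if $\rho>s_0/2$, and otherwise it too follows from Lemma~\ref{lem:average} and~\eqref{eq:count}.

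We can now define
$$
g(x)=f(x)+\sum_{j,z}a_{j,z}(x)e_{j,z}(x).
$$
Since $g(x)=f(x)$ outside $B_x$, assertion (1) holds.

\smallskip
\emph{Proof of (2).} Fix $\omega$, and let $j(x)$ be the least $j\ge0$ with $\sigma(x)<2^j$. We have $g(x)=\int f\,d\pi_x$ for the probability measure
$$
\pi_x=\theta_0(\sigma(x))\delta_x+\sum_{j,z}a_{j,z}(x)\nu_x^{j,z}.
$$
Only the indices $j(x)$ and $j(x)+1$ contribute to $\pi_x$, so it is supported on $N_{j(x)}\cap B(x,2^{j(x)+1})$. Let $x_j$ be a point of $N_j$ closest to $x$. By~\eqref{eq:good} we have $|g(x)-f(x_{j(x)})|\lesssim2^{j(x)}$, and $|f(x_j)-f(x_{j+1})|\lesssim2^j$ for $j\ge j(x)$. Thus $|g(x)-f(x_j)|\lesssim2^j$ for all $j\ge j(x)$.

Take $x\ne y$ with $j(x)\ge j(y)$. Suppose first that $4d\ge2^{j(x)}$, and let $j=\lceil\log_2(4d)\rceil$. Then $|f(x_j)-f(y_j)|\lesssim2^j$ by~\eqref{eq:good}, and so $|\nabla g|\lesssim d$.

Suppose next that $4d<2^{j(x)}$. Then $j(x)\ge3$ and $\sigma(y)\ge\sigma(x)-d/100>2^{j(x)-2}$, so $j(y)\ge j(x)-1\ge2$. Both $\pi_x$ and $\pi_y$ are supported on $N_{j(y)}\cap B(y,5\cdot2^{j(y)})$, where $f$ oscillates by $O(2^{j(x)})$. By~\eqref{eq:phi}, \eqref{eq:tv} and the Lipschitz bound for $\theta_j\circ\sigma$, we have $\|\pi_x-\pi_y\|_1\lesssim\kappa L^2d/2^{j(x)}$. Hence $|\nabla g|\lesssim\kappa L^2d$, which proves (2).

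\smallskip
\emph{Proof of (3).} Write
\begin{equation}\label{eq:leibniz}
\nabla(g-f)=\sum_{j,z}a_{j,z}(x)\nabla e_{j,z}+\sum_{j,z}(\nabla a_{j,z})\,e_{j,z}(y).
\end{equation}
We have $\sum_{j,z}a_{j,z}(x)\le1$. By Jensen's inequality, \eqref{eq:overlap} and~\eqref{eq:e}, the $q$th power of the $L_q(\mu)$ norm of the first sum is therefore at most
\begin{align*}
\sum_{j,z}\varphi_{j,z}(x)\|\nabla e_{j,z}\|_{L_q(E_{j,z})}^q
&\lesssim_p\kappa^q\sum_{j,z}\varphi_{j,z}(x)\Big(\int_{E_{j,z}}|\nabla f|^qd\mu+\frac{\beta^qd^q}{L^q}\Big)\\
&\lesssim\kappa^q\Big(\int_{B_x}|\nabla f|^qd\mu+\beta^qd^q\Big)\lesssim(\kappa\beta d)^q.
\end{align*}
For the second sum, note that
$$
|\nabla a_{j,z}|\le\big(|\nabla\varphi_{j,z}|+\varphi_{j,z}(y)d/2^j\big)\mathbf 1_{E_{j,z}}.
$$
By~\eqref{eq:phi} and~\eqref{eq:e}, each of the $O(L)$ values of $j$ contributes $O(\kappa\beta d/L)$ to its norm. Altogether, $\|\nabla(g-f)\|_{L_q(\mu)}\lesssim_p\kappa\beta d$.

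The function in (3) equals $\nabla(g-f)+\nabla f\cdot\mathbf 1_{\{|\nabla f|>d\}}$. By the preceding estimate, \eqref{eq:tail} and~\eqref{eq:beta}, its $L_q(\mu)$ norm is $O_p(\kappa\beta d)$. By (2) it is bounded by $2\Lambda d$. The $p$th power of its $L_p(\mu)$ norm is thus at most
$$
(2\Lambda d)^{p-q}\cdot O_p\big((\kappa\beta d)^q\big)\lesssim_p\kappa^p(\log\Lambda)d^p.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
It suffices to obtain distortion $1+O(\e)$ for small $\e$. Define $M$ by $\log M=(C_p\kappa/\e)^p\log\Lambda$, with $C_p$ large. For $\omega=(i,t)$ write $\omega/M=(i,t/M)$, and put
$$
h_\omega=Mg_{\omega/M}-g_\omega.
$$
The operator that sends $u(\omega)$ to $Mu(\omega/M)$ is an isometry of $L_p(\mu)$. It fixes $f(x)$, and it multiplies the measure of the support of a function by $M^{-p}$. By Lemma~\ref{lem:truncate}, each $h_\omega$ is therefore $2M\Lambda$-Lipschitz, and $\mu\{\omega:h_\omega(x)\ne0\}\le2\Lambda$ for every $x$. Moreover, $\nabla h$ is within $O_p(\kappa(\log\Lambda)^{1/p}d)$ of $\nabla f\cdot\mathbf 1_{\{d<|\nabla f|\le Md\}}$ in $L_p(\mu)$. By the choice of $M$,
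\begin{equation}\label{eq:h}
1-\e\le\frac{\|\nabla h\|_{L_p(\mu)}}{(p\log M)^{1/p}d}\le1+\e.
\end{equation}

Let $\Pi$ be a Poisson process of intensity $\mu/M$ on $\{\omega:h_\omega\not\equiv0\}$, which has finite measure, and let $H=\sum_{\omega\in\Pi}h_\omega$. Fix $x\ne y$ and put $I=\|\nabla h/d\|_{L_p(\mu)}^p\ge1$. The number $n_{xy}$ of points $\omega\in\Pi$ with $\nabla h_\omega\ne0$ is Poisson with mean $\xi\le4\Lambda/M$. The variable
$$
Y_{xy}=|\nabla H/d|^p\,\mathbf 1_{\{n_{xy}\le M\}}
$$
takes values in $[0,M^{3p}]$. Conditioning on $n_{xy}$ and using the triangle inequality in $L_p$ gives
$$
e^{-\xi}\frac IM\le\mathbb EY_{xy}\le\frac IM\sum_{j\ge1}\frac{j^p\xi^{j-1}}{j!}.
$$
As $C_p$ is large, this means that $|\mathbb EY_{xy}-I/M|\le\e I/M$.

Take $k=\lceil M^{6p+6}\rceil$ independent copies of $H$, and note that $\e\ge1/M$. By Hoeffding's inequality, the empirical mean of $Y_{xy}$ differs from $\mathbb EY_{xy}$ by more than $\e/M$ with probability at most $2e^{-2M^2}$. The probability that $n_{xy}>M$ in some copy is at most $k2^{-M}$. By~\eqref{eq:packing}, $\log|X|\le\Lambda\le\sqrt M$. So there is an outcome in which neither event occurs for any pair. By~\eqref{eq:h}, the $k$ copies of $H$ are then the coordinates of an embedding of $X$ into $\ell_p^k$ with distortion $1+O(\e)$. Finally, $\log k\lesssim_p\kappa^{p+1}\e^{-p}\log L$.
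\end{proof}

\section{Proof of Theorem~\ref{thm:main4}}

In this section $X$ is a finite metric space satisfying~\eqref{eq:packing}, $\eta\in(0,1/3]$ is a parameter, and $W=\log(1/\eta)$. To a map $F$ from $X$ to a normed space we associate the metric
$$
\rho_F=\|\nabla F\|+\eta d.
$$

The proof is an induction on the number of scales. Its main step replaces $F$ by a map that is locally of low dimension, while acting on each increment almost like an average of contractive projections. Uniform convexity then makes the successive corrections summable, in the same way as for martingale differences~\cite{Pis75}.

We use the following standard fact; compare~\cite{PR75}. Given $\gamma>0$ and $v_1,\dots,v_J$ in the unit ball of $\ell_p^N$, there is a contractive linear projection $E$ on $\ell_p^N$ such that
\begin{equation}\label{eq:PR}
\operatorname{rank}E\le(2J/\gamma+1)^J\qquad\text{and}\qquad\max_l\|Ev_l-v_l\|\le\gamma.
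\end{equation}
To see this, let $h=(\sum_l|v_l|^p)^{1/p}$, and partition the support of $h$ into at most $(2J/\gamma+1)^J$ sets on which every $v_l/h$ varies by at most $\gamma/J$. Let $Eu$ be $h$ times the conditional expectation of $u/h$ with respect to this partition and the measure with weights $h^p$.

\begin{lemma}\label{lem:smooth}
For $\delta\in(0,1)$ there is $A=A(p,\kappa,\delta)\ge1$ with the following property. For every $2$-Lipschitz $F:X\to\ell_p^N$ and $r>0$ there is $G:X\to\ell_p^N$ such that:
\begin{enumerate}
\item $\|G(x)-F(x)\|\le r$ for all $x$;
\item $G$ maps every ball of radius $\eta^Ar$ into a linear subspace of dimension at most $AW$;
\item for every pair of points there is a convex combination $T$ of contractive projections with $\|\nabla G-T\nabla F\|\le\delta\rho_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\delta\le1/2$, and it suffices to prove (3) with $O(\kappa\delta)$ in place of $\delta$. Write $\rho=\rho_F$, so that $\eta d\le\rho\le3d$. Put
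$$
R=\delta^{-3},\qquad J=\lceil W/\delta\rceil,\qquad s_i=r(10R)^{-i}\quad(0\le i\le J).
$$
Let $Y$ be an $s_J/3$-net of $(X,d)$ and $v_i(x)=\log|Y\cap B_\rho(x,s_i)|$. Then $v_J(x)\ge0$, and $v_0(x)\lesssim\kappa J\log R$ by~\eqref{eq:packing}. For $1\le i\le J$ let
$$
\Gamma_i=\{x:v_{i-1}(x)-v_i(x)\le\Theta\},\qquad\text{where}\quad\Theta=C\kappa\delta^{-1}\log R.
$$
If the universal constant $C$ is large, each point lies outside $\Gamma_i$ for at most $\delta J$ indices $i$. Note also that $\Theta/R\lesssim\kappa\delta$.

Let $Z_i$ be a maximal subset of $\Gamma_i$ with mutual $\rho$-distances greater than $2s_i$. Every $\rho$-ball of radius $4Rs_i$ contains at most $e^\Theta$ points of $Z_i$. Indeed, choose among these points a point $z$ that minimizes $v_i$. The $\rho$-balls of radius $s_i$ around the points are disjoint and lie in $B_\rho(z,s_{i-1})$, so their number is at most $e^{v_{i-1}(z)-v_i(z)}$.

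By~\eqref{eq:PR}, for each $z\in Z_i$ there is a contractive projection $E_{i,z}$ of rank $O_{\kappa,\delta}(1)$ such that the map
$$
e_{i,z}(x)=(I-E_{i,z})(F(x)-F(z))
$$
has norm at most $s_i$ on $Z_i\cap B_\rho(z,3Rs_i)$. Let $X_i=\{x:\rho(x,\Gamma_i)\le2s_i\}$. Every point of $X_i$ is within $\rho$-distance $4s_i$ of $Z_i$, and $e_{i,z}$ is $2$-Lipschitz for $\rho$. Hence
\begin{equation}\label{eq:small}
\|e_{i,z}(x)\|\le9s_i\qquad\text{if }x\in X_i\text{ and }\rho(x,z)\le(2R+1)s_i.
\end{equation}

For $x\in X_i$ let $(\varphi_{i,z}(x))_{z\in Z_i}$ be the average over $s\in[Rs_i,2Rs_i]$ of the uniform probability measure on $Z_i\cap B_\rho(x,s)$. By Lemma~\ref{lem:average},
\begin{equation}\label{eq:phi2}
s_i\sum_z|\nabla\varphi_{i,z}|\le\frac{4\Theta}R\rho\lesssim\kappa\delta\rho
\qquad\text{if }x,y\in X_i\text{ and }\rho\le s_i.
\end{equation}

Next we choose weights for the scales. Let $\psi_i=\max\{0,1-\rho(\cdot,\Gamma_i)/s_i\}$, with $\psi_i=0$ if $\Gamma_i$ is empty, and put
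$$
b_i=\min\Big\{1,\frac2J\sum_{l=1}^i\psi_l\Big\},\qquad b_0=0,\qquad a_i=b_i-b_{i-1}.
$$
Then $0\le a_i\le2\psi_i/J$ and $\sum_ia_i=1$. We have $s_l|\nabla\psi_l|\le\rho$, and $\nabla\psi_l=0$ when both points lie in $\Gamma_l$. Since the $s_i$ decrease geometrically, it follows that
\begin{equation}\label{eq:weights}
\sum_is_i|\nabla a_i|\lesssim\frac1J\sum_ls_l|\nabla\psi_l|\le2\delta\rho.
\end{equation}

Define $Q_i=a_i\sum_z\varphi_{i,z}e_{i,z}$ on $X_i$ and $Q_i=0$ elsewhere, and let
$$
G(x)=F(x)-\sum_iQ_i(x)=\sum_{i,z}a_i(x)\varphi_{i,z}(x)\big(F(z)+E_{i,z}(F(x)-F(z))\big).
$$
By~\eqref{eq:small} we have $\|Q_i(x)\|\le18s_i/J$, which gives (1). On a ball $B(x_0,s_J/3)$, the last sum involves only those $z\in Z_i$ that lie in $B_\rho(x_0,3Rs_i)$. There are at most $Je^\Theta$ such pairs $(i,z)$. On this ball $G$ takes values in the span of the corresponding vectors $F(z)$ and ranges of $E_{i,z}$. Since $J\lesssim_\delta W$, this gives (2).

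To prove (3), fix $x\ne y$. The indices with $s_i<\rho$ contribute at most $O(\rho/J)=O(\delta\rho)$ to $\sum_i\|\nabla Q_i\|$. Suppose that $s_i\ge\rho$ and that $a_i(x),a_i(y)$ are not both zero. Then $x,y\in X_i$, and
$$
\nabla Q_i=a_i(x)\sum_z\varphi_{i,z}(x)(I-E_{i,z})\nabla F+\sum_z\nabla(a_i\varphi_{i,z})\,e_{i,z}(y).
$$
By~\eqref{eq:small} and~\eqref{eq:phi2}, the second sum has norm $O(s_i|\nabla a_i|+\kappa\delta\rho/J)$. By~\eqref{eq:weights} these bounds add up to $O(\kappa\delta\rho)$. Thus (3) holds with
$$
T=I-\sum_{i:\,s_i\ge\rho}\sum_za_i(x)\varphi_{i,z}(x)(I-E_{i,z}),
$$
which is a convex combination of $I$ and the projections $E_{i,z}$.
\end{proof}

The uniform convexity of $\ell_p$ (see~\cite{BCL94}) says that for some $c_p>0$,
$$
2\Big\|\frac{u+v}2\Big\|^\pp+c_p\|u-v\|^\pp\le\|u\|^\pp+\|v\|^\pp.
$$
If $T$ is a contractive projection, then $\|Tv\|\le\|(v+Tv)/2\|$, and hence $\|Tv\|^\pp+c_p\|v-Tv\|^\pp\le\|v\|^\pp$. The left side is convex in $T$, so the inequality extends to convex combinations. Assertion (3) of Lemma~\ref{lem:smooth} therefore implies that $\rho_G\le(1+\delta)\rho_F$ and
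\begin{equation}\label{eq:convex}
c_p\|\nabla(F-G)\|^\pp\le\|\nabla F\|^\pp-\|\nabla G\|^\pp+O_p\big(\delta\rho_F^\pp\big).
\end{equation}

We will twice use the following cutoffs. By~\eqref{eq:packing}, an $r$-net $Z$ of $X$ can be colored with at most $40^\kappa$ colors so that points of the same color are more than $10r$ apart. For $z\in Z$ let $\chi_z:X\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $B(z,2r)$, and equal to $0$ outside $B(z,3r)$.

\begin{lemma}\label{lem:local}
Let $F$ be $2$-Lipschitz, $t>0$, and $Z$ a $t/\eta$-net of $X$. For each $z\in Z$ let $u_z:(X,\rho_F)\to\ell_\infty^k$ be $1$-Lipschitz. Then there is an $O(1)$-Lipschitz map $S:(X,\rho_F)\to\ell_\infty^{O_\kappa(k)}$, bounded by $O(t)$, such that $\|\nabla S\|_\infty\ge\|\nabla u_z\|_\infty$ whenever $d(x,z)\le t/\eta$ and $d(x,y)\le t$.
\end{lemma}

\begin{proof}
For each color and each $l\le k$, take as coordinates of $S$ the real and imaginary parts of
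$$
3t\sum_z\chi_z\exp(\sqrt{-1}\,u_{z,l}/t),
$$
where $z$ runs over the points of that color. The summands have disjoint supports, and $\chi_z$ is $1/t$-Lipschitz for $\rho_F$. This gives the upper bounds. For $x,y,z$ as in the statement, $\chi_z(x)=\chi_z(y)=1$ and $|\nabla u_{z,l}|\le3t<\pi t$. So the increment of the displayed function has modulus at least $(6/\pi)|\nabla u_{z,l}|\ge\sqrt2|\nabla u_{z,l}|$.
\end{proof}

Fix an integer $m\ge2$, to be chosen at the end. Put $\delta=1/(10m)$, let $A$ be given by Lemma~\ref{lem:smooth}, and set $\Lambda=\eta^{-A-2}$. From now on $\eta$ is assumed to be small in terms of $p,\kappa,m$, and $O_*(\cdot)$ allows constants that depend on these three parameters.

Call $U:X\to\ell_\pp^k$ a \emph{$(k,D,\tau)$-sketch of $F$ on $[a,b]$} if $\|U(x)\|\le Db$ for all $x$ and
\begin{align*}
\|\nabla U\|&\le D(\|\nabla F\|+\tau d)&&\text{for all pairs},\\
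\|\nabla U\|&\ge\|\nabla F\|-\tau d&&\text{for all pairs with }a\le d\le b.
\end{align*}

\begin{lemma}\label{lem:short}
If $b/a\le\Lambda^3$, then every $1$-Lipschitz $F:X\to\ell_p^N$ has an $(O_*(W^2),O_*(W^3),\eta)$-sketch on $[a,b]$.
\end{lemma}

\begin{proof}
Every $J$-point metric space embeds into $\ell_\infty^{O(\log^2J)}$ with distortion $O(\log J)$~\cite{Bou85,Mat96}. For each point $z$ of a $b/\eta$-net of $X$, take an $\eta^3a$-net of $B(z,2b/\eta)$. It has $e^{O_*(W)}$ points. Embed it with respect to the metric $\rho_F$, and extend each coordinate to $X$ without increasing its Lipschitz constant. We obtain a $1$-Lipschitz map $u_z:(X,\rho_F)\to\ell_\infty^{O_*(W^2)}$ that contracts distances in this net by a factor of at most $O_*(W)$.

If $x,y\in B(z,2b/\eta)$ and $d\ge a$, then $\rho_F\ge\eta a$, while each of $x,y$ is within $\rho_F$-distance $2\eta^3a$ of the net. As $\eta$ is small, $\|\nabla u_z\|_\infty\ge\rho_F/O_*(W)$. Apply Lemma~\ref{lem:local} with $t=b$ and multiply the resulting map by $O_*(W)$. Passing from the $\ell_\infty$ norm to the $\ell_\pp$ norm costs at most a further factor of $O_*(W^2)$.
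\end{proof}

It is crucial that the constant $C_0$ in the next lemma does not depend on $m$.

\begin{lemma}\label{lem:induction}
There are integers $C_0=C_0(p,\kappa)$ and $C_1=C_1(p,\kappa,m)$ with the following property. For an integer $l\ge0$ put
$$
D_l=C_1W^3C_0^l,\qquad\tau_l=m^lD_l\eta,\qquad
k_l=\lceil C_1W^2\rceil\cdot\begin{cases}(C_0m)^l&\text{if }p\ne2,\\ C_0^l&\text{if }p=2.\end{cases}
$$
If $\tau_l\le1$ and $\log_2(b/a)\le m^l$, then every $1$-Lipschitz $F:X\to\ell_p^N$ has a $(k_l,D_l,\tau_l)$-sketch on $[a,b]$.
\end{lemma}

\begin{proof}
The case $l=0$ follows from Lemma~\ref{lem:short}. Let $l\ge1$ and write $(k,D,\tau)=(k_{l-1},D_{l-1},\tau_{l-1})$, so that $D\eta\le\tau$. Let $b=r_1\ge\dots\ge r_{m+1}=a$ be a geometric progression. If $r_i<\Lambda^3r_{i+1}$, the direct sum of the $m$ sketches given by Lemma~\ref{lem:short} on the intervals $[r_{i+1},r_i]$ suffices. So assume that $r_i\ge\Lambda^3r_{i+1}$. Let $P_i$ be the sketch of $F$ on $[r_{i+1},\Lambda^3r_{i+1}]$ given by Lemma~\ref{lem:short}. The lower bound then remains to be proved for pairs such that, for some $i$,
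\begin{equation}\label{eq:range}
\Lambda^3r_{i+1}\le d\le r_i.
\end{equation}

\smallskip
\emph{The decomposition.} Put $G_{m+1}=F$. For $i=m,\dots,1$, obtain $G_i$ by applying Lemma~\ref{lem:smooth} to $G_{i+1}$ with $r=\Lambda r_i$. This is legitimate because $\rho_{G_i}\le(1+\delta)^m\rho_F\le2d$. The maps $H_i=G_{i+1}-G_i$ are $4$-Lipschitz. Since $m\delta\le1$, summing~\eqref{eq:convex} gives
\begin{equation}\label{eq:sum}
\sum_{i=1}^m\|\nabla H_i\|^\pp\lesssim_p\rho_F^\pp.
\end{equation}
The uniform distance between $F$ and $G_{i+1}$ is at most $m\Lambda r_{i+1}$. So under~\eqref{eq:range},
\begin{equation}\label{eq:split}
\|\nabla F\|\le\|\nabla H_i\|+\|\nabla G_i\|+\eta d.
\end{equation}

On each ball $B(z,2r_i/\eta)$, the map $G_i$ takes values in a subspace of dimension at most $AW$. By Auerbach's lemma and the Hahn--Banach theorem, there are at most $AW$ norm-one functionals $\xi$ on $\ell_p^N$ such that $\|v\|\le AW\max_\xi|\xi(v)|$ on this subspace. Apply Lemma~\ref{lem:local} to $G_i$, with $t=r_i$ and $u_z=(\xi\circ G_i)_\xi$, and multiply the result by $AW$. We obtain a map $S_i$ into $\ell_\pp^{O_*(W)}$ which is $O_*(W^2)$-Lipschitz for $\rho_F$, is bounded by $O_*(W^2)r_i$, and satisfies $\|\nabla S_i\|\ge\|\nabla G_i\|$ when $d\le r_i$.

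By induction, $H_i/4$ has a $(k,D,\tau)$-sketch $U_i$ on $[r_{i+1},r_i]$. Let $U$ be the $\ell_\pp$ direct sum of all the maps $8U_i$, $2S_i$ and $P_i$. By~\eqref{eq:split}, a pair as in~\eqref{eq:range} satisfies
$$
\|\nabla U\|\ge4\|\nabla U_i\|+\|\nabla S_i\|\ge\|\nabla F\|-5\tau d.
$$
By~\eqref{eq:sum}, every pair satisfies
$$
\Big(\sum_{i=1}^m\|\nabla U_i\|^\pp\Big)^{1/\pp}\lesssim_pD(\|\nabla F\|+m\tau d).
$$
If $C_1$ is large, the maps $S_i$ and $P_i$ together use at most $k$ coordinates, and their direct sum is $D$-Lipschitz for $\rho_F$ and bounded by $Db$. Also $\sum_i\|U_i(x)\|\lesssim Db$. Thus $U$ is an $((m+1)k,O_p(D),O(m\tau))$-sketch. This completes the induction when $p\ne2$.

\smallskip
\emph{Reusing coordinates when $p=2$.} It suffices to replace $(U_1,\dots,U_m)$ in the above construction by a map $\Psi$ into a Euclidean space of dimension $O_\kappa(k)$, bounded by $O_\kappa(Db)$, such that
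\begin{align}
\|\nabla\Psi\|&\lesssim_\kappa\Big(\sum_i\|\nabla U_i\|^2\Big)^{1/2}+mD\eta d&&\text{for all pairs},\label{eq:up}\\
\|\nabla\Psi\|&\ge\|\nabla U_i\|-O(D\eta d)&&\text{under \eqref{eq:range}}.\label{eq:down}
\end{align}
We will place each scale orthogonally to the coarser ones. This idea of Nash was used for snowflake embeddings in~\cite{Tao21,Ryo26}.

Apply Lemma~\ref{lem:smooth} to the $2$-Lipschitz map $U_i/D$ with $r=\Lambda^2r_{i+1}$, and multiply by $D$. The resulting map $V_i:X\to\ell_2^k$ satisfies
$$
\|V_i(x)-U_i(x)\|\le D\Lambda^2r_{i+1},\qquad\|V_i(x)\|\le2Dr_i,
$$
and $\|\nabla V_i\|\le2\|\nabla U_i\|+D\eta d$. It sends every ball of radius $4\Lambda r_{i+1}$ into a subspace of dimension at most $AW$.

For each $i$ take a colored $\Lambda r_i$-net $Z_i$, with cutoffs $\chi_{i,z}$ as before, using the same set of colors for all $i$. For each color $c$ define, successively for $i=1,\dots,m$,
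$$
\Psi_i^c=\sum_{z\in Z_i\text{ of color }c}\chi_{i,z}\,O_{i,z}V_i.
$$
Here $O_{i,z}:\ell_2^k\to\ell_2^{2k}$ is a linear isometry whose range is orthogonal to all the values that $\Psi_1^c,\dots,\Psi_{i-1}^c$ take on $B(z,4\Lambda r_i)$. To see that it exists, note that for each $j<i$ this ball meets the support of at most one summand of $\Psi_j^c$. So the values in question span a subspace of dimension at most $mAW\le k$. Let $\Psi$ be the Euclidean direct sum over the colors of the maps $\Psi^c=\sum_i\Psi_i^c$. It has the required dimension and uniform bound.

Fix a pair $x,y$ and a color $c$. The indices with $\Lambda r_i<d$ contribute $O(D\eta d)$ in total to $\nabla\Psi^c$, because $\|\Psi_i^c\|\le2Dr_i$ pointwise. If $\Lambda r_i\ge d$, then at most one cutoff $\chi_{i,z}$ of color $c$ is nonzero on $\{x,y\}$, and for that $z$ both points lie in $B(z,4\Lambda r_i)$. Hence the vectors $\nabla\Psi_i^c$ with $\Lambda r_i\ge d$ are mutually orthogonal, and $\|\nabla\Psi_i^c\|\le\|\nabla V_i\|+2D\eta d$. This proves~\eqref{eq:up}.

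Under~\eqref{eq:range}, choose $z\in Z_i$ with $d(x,z)\le\Lambda r_i$, and let $c$ be its color. Then $\|\nabla\Psi_i^c\|=\|\nabla V_i\|\ge\|\nabla U_i\|-2D\eta d$, and~\eqref{eq:down} follows by orthogonality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main4}]
Choose $m\ge2$ so that $C_0\le m^{\alpha/2}$. By increasing $L$ and adjusting the constant in the theorem, we may assume that $L$ is large in terms of $p,\kappa,\alpha$. Let $\eta=L^{-4}$ and $l=\lceil\log_mL\rceil$. Then $m^l\le mL$, $C_0^l\le(mL)^{\alpha/2}$ and $W=4\log L$. Consequently $D_l\le L^\alpha$, $\tau_l\le1/L$ and $k_l\le L^{1+\alpha}$, with $k_l\le L^\alpha$ if $p=2$. The sketch of $F$ on $[1,2^L]$ given by Lemma~\ref{lem:induction} is the required map $U$.
\end{proof}

\end{document}
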